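\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\para}{\par\medskip\refstepcounter{theorem}\noindent{\bf(\thetheorem)}\ }
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Rees}{Rees}
\DeclareMathOperator{\GD}{GD}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ker}{Ker}
\newcommand{\SL}{\mathit{SL}}
\newcommand{\GL}{\mathit{GL}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\PP}{\mathbb P}
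\newcommand{\ZZ}{\mathbb Z}

\title{Good filtrations and strong $F$-regularity of the ring of
generalized theta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a simply connected almost simple group, $C$ a general pointed
curve of any genus in characteristic $p$, and $R$ the Cox ring of the stack
of parabolic $G$-bundles on $C$. We prove that $R$ is finitely generated
and strongly $F$-regular, and that it obeys the Verlinde formula, provided
that $p$ avoids a finite set depending only on $G$. This set contains the
torsion primes of $G$, and it is empty for $\SL_r$. So the moduli spaces of
semistable parabolic vector bundles on $C$ with fixed determinant are
globally $F$-regular in every positive characteristic.
\end{abstract}

\section{Introduction}

In this paper $k$ is an algebraically closed field, of characteristic $p>0$
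unless otherwise stated, and $G$ is a simply connected almost simple
Chevalley group. Let $T$ be a maximal torus, $B=TU$ the negative Borel
subgroup, $\Pi$ the set of simple roots, $\theta$ the highest root, and
$\rho$ the sum of the fundamental weights. We write $\nabla(\lambda)$ for
the dual Weyl module of highest weight $\lambda$, and put
$\lambda^*=-w_0\lambda$.

Let $(C,x)$ be a smooth projective curve of genus $g$ with distinct marked
points $x=(x_1,\dots,x_n)$. Let $\cM(C,x)$ be the stack of $G$-bundles on
$C$ with a reduction to $B$ at each $x_j$. Its line bundles
$\cL(\ell;\lambda)$ are indexed by a {\em level} $\ell\in\ZZ$ and by
weights $\lambda\in X(T)^n$. The {\em ring of generalized theta functions}
is
\[
R(C,x)=\bigoplus_{\ell,\lambda}H^0(\cM(C,x),\cL(\ell;\lambda)).
\]
Over $\mathbb C$, the dimensions of the summands depend only on
$(g,\ell,\lambda)$, and they are computed by the Verlinde formula
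\cite{TUY,BL,Faltings94,KNR,LS}. We say that $R(C,x)$ {\em obeys the
Verlinde formula} if all its summands have these dimensions. Our main
result is as follows.

\begin{trivlist}\item[\bf Theorem~\ref{main.thm}]\it
There is a finite set of primes $\Sigma(G)$, empty for $G=\SL_r$, with the
following property. Let $p\notin\Sigma(G)$ and $2g-2+n>0$. Then for all
$(C,x)$ in a dense open subset of $M_{g,n}\otimes\mathbb F_p$, the ring
$R(C,x)$ is a finitely generated strongly $F$-regular Gorenstein UFD, and
it obeys the Verlinde formula.
\end{trivlist}

A projective variety is {\em globally $F$-regular} if the section ring of
an ample line bundle is strongly $F$-regular. Such a variety is
Cohen--Macaulay and Frobenius split, and its nef line bundles have no
higher cohomology \cite{Smith}.

\begin{trivlist}\item[\bf Corollary~\ref{vector.thm}]\it
Let $p$ be any prime and $r\geq2$. Assume that $(C,x)$ is general, or that
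$r=2$ and $C$ is $\PP^1$ or a Mumford curve, with $x$ arbitrary. Then every
nonempty moduli space of semistable parabolic bundles on $(C,x)$ of rank
$r$ with fixed determinant is globally $F$-regular.
\end{trivlist}

Hashimoto \cite{Has01,Has} proved that if $S=\Sym V$ has a good filtration,
then $S^G$ and $S^{U_P}$ are strongly $F$-regular. This controls the
{\em local} structure of the moduli spaces of vector bundles \cite{VM}. The
{\em global} problem goes back to Mehta and Ramadas \cite{MR}. They proved
Frobenius splitting in rank two for a generic curve and $p\geq5$, and
conjectured it, with fixed determinant, for every curve. Sun and Zhou
\cite{SZ1} extended the conjecture to global $F$-regularity in every rank,
and proved that the complex moduli spaces are of globally $F$-regular type.
There $p$ must be large with respect to the curve and the discrete data.
The closest earlier result known to us is \cite{SZ2}, which gives Frobenius
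splitting for a generic pointed curve when $p>3r$.

Corollary~\ref{vector.thm} proves the conjecture of Sun and Zhou for
general curves, with no condition on $p$, and that of Mehta and Ramadas
for Mumford curves. We do not prove either conjecture for every curve. For
the other groups our bound on $p$ is not effective, but it does not depend
on the genus, the number of points, the level or the weights. Some bound is
necessary.

\begin{trivlist}\item[\bf Theorem~\ref{torsion.thm}]\it
If $p$ is a torsion prime of $G$, then the Verlinde formula fails in
characteristic $p$ for the projective line with three marked points.
\end{trivlist}

Section~2 collects the facts on $F$-singularities, good filtrations and
stacks of bundles that we need.

Section~3 treats the projective line, and contains the two main new points.
First, for $\SL_r$ we present $R(\PP^1,x)$ as a ring of invariants of a
complete intersection which has a good filtration. This gives the Verlinde
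formula. Second, we show that the classical Frobenius splitting of $G/B$,
translated by the permutation $(1,3,5,\dots,6,4,2)$, splits the ring of the
three-pointed line along the theta divisor. Away from that divisor, the
main theorem of \cite{Has} applies.

In Section~4 we prove the main theorem by degenerating the curve. The use
of nodal curves is due to \cite{MR}, and the degeneration of the ring is
the one that Manon \cite{Manon} constructed over $\mathbb C$. In
characteristic $p$ we replace the factorization theorem by the good
filtration of $k[G]$ and a comparison of dimensions.

Section~5 gives the applications to moduli spaces, and Section~6 deals with
the torsion primes.

\section{Preliminaries}

\para
Let $A$ be a domain of characteristic $p$, and $e\geq1$. An additive map
$\varphi:A\to A$ is {\em $p^{-e}$-linear} if
$\varphi(a^{p^e}b)=a\varphi(b)$ for all $a,b$. Such a map extends to every
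localization of $A$. An $F$-finite Noetherian domain is {\em strongly
$F$-regular} if each nonzero element is sent to $1$ by such a map. It is
{\em $F$-rational} if each ideal of height $h$ with $h$ generators is
tightly closed.

\begin{lemma}\label{F.thm}
Let $A$ be an $F$-finite Noetherian domain.
\begin{description}
\item[(i)] If $A[1/c]$ is strongly $F$-regular and some $p^{-e}$-linear map
sends $c$ to $1$, then $A$ is strongly $F$-regular.
\item[(ii)] Strong $F$-regularity passes to direct summand subrings, and to
tensor products of finitely generated positively graded $k$-algebras.
\item[(iii)] A strongly $F$-regular ring is $F$-rational. An $F$-rational
UFD of finite type over $k$ is Gorenstein and strongly $F$-regular.
\item[(iv)] Let $A=\bigoplus_{i\geq0}A_i$ be graded, with $A_0=k$ or
$k[[\varpi]]$. If $A/fA$ is $F$-rational for a nonzero homogeneous nonunit
$f$, then $A$ and its localizations are $F$-rational.
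\item[(v)] Let $A$ be geometrically integral and of finite type over a
field $K$. If $A\otimes_KK'$ is $F$-rational for all finite extensions
$K'/K$, then so is $A\otimes_K\bar K$.
\end{description}
\end{lemma}

\begin{proof}
{\bf(i)} is \cite[(3.3)]{HH89}. {\bf(ii)} is \cite[(3.1)]{HH89} and
\cite[(5.2)]{Has03}. {\bf(iii)} follows from \cite[Lemma~2.4]{Has} and
\cite{Murthy}.

{\bf(iv)} By \cite[(4.2)]{HH94}, $F$-rationality is a local property, and
$A$ is $F$-rational at its homogeneous maximal ideal. The non-$F$-rational
locus is closed \cite{Velez} and stable under $k^\times$. So its ideal is
homogeneous, and must be the unit ideal.

{\bf(v)} An ideal, an element of its tight closure, and a multiplier
witnessing this are defined over some $K'$. The assertion follows by
faithful flatness.
\end{proof}

\para\label{good.par}
A module over a reductive group is {\em good} if it has a filtration with
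dual Weyl modules as factors. Tensor products of good modules are good
\cite{Mathieu}. For a finite dimensional good module, the dimensions of the
spaces of highest weight vectors are determined by the character. Let $\GD$
denote the good dimension, so that $M$ is good if and only if
$\GD(M)\leq0$. If $\Sym Q$ is good, then $\GD(\bigwedge^iQ)\leq i-1$ for
$i\geq1$ \cite[Lemma~7.10]{Has}.

We set $A_G=k[G]^U=\bigoplus_\lambda\nabla(\lambda)$. The algebra $k[G]$
has an exhaustive multiplicative filtration by $G\times G$-submodules,
indexed by $\mathbb N$, such that
\begin{equation}\label{gr.eq}
\gr k[G]\cong\bigoplus_\lambda\nabla(\lambda)\boxtimes\nabla(\lambda^*)
\subset A_G\otimes A_G
\end{equation}
as algebras. This is the Popov--Grosshans filtration, see \cite{Grosshans}
and \cite[Section~3]{Has}.

\para\label{stack.par}
For a family of nodal curves, the stack $\Bun_G$ of $G$-bundles is smooth
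over the base, with geometrically integral fibers. For a family of smooth
curves with a section, $\Bun_G$ carries a line bundle $\Theta$ which is the
positive generator of the Picard group of each fiber \cite{Faltings03}. On
the fibers, $(\det R\Gamma(\ad E))^{-1}\cong\Theta^{2h^\vee}$, where
$h^\vee$ is the dual Coxeter number. The bundle $\cL(\ell;\lambda)$ is the
product of $\Theta^\ell$ and the line bundles of weights $\lambda_j$ on the
flag bundles at the $x_j$. In this way $\Pic\cM(C,x)=\ZZ\oplus X(T)^n$.

Put $\hat\Pi=\Pi\cup\{-\theta\}$. Through every point of $\cM(C,x)$ pass
the Schubert lines of the affine flag variety at $x_j$. They are indexed by
$\hat\Pi$, and the degrees of $\cL(\ell;\lambda)$ on them are
\begin{equation}\label{degree.eq}
m_\alpha=\langle\lambda_j,\alpha^\vee\rangle\quad(\alpha\in\Pi),\qquad
m_{-\theta}=\ell-\langle\lambda_j,\theta^\vee\rangle.
\end{equation}
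These are nonnegative if $\cL(\ell;\lambda)$ has a nonzero section. So only
finitely many $\lambda$ occur in each level, no negative level occurs, and
the part of level zero consists of the constants.

The formation of $R(C,x)$ commutes with field extensions. If
$x'\subset x$, then $R(C,x')$ is the part of $R(C,x)$ where the weights at
the omitted points vanish. So it inherits finite generation, strong
$F$-regularity and the Verlinde formula. We may therefore always assume
that $n\geq3$.

\para\label{verlinde.par}
Let $v_g(\ell;\lambda)$ be the dimension of $H^0(\cL(\ell;\lambda))$ in
characteristic zero. Consider a stable $n$-pointed curve of genus $g$ whose
normalization is a disjoint union of projective lines $C_v$. Let $x_v$
consist of the marked points and the branches of nodes on $C_v$. The
factorization rule \cite{TUY,LS} states that
\begin{equation}\label{factor.eq}
v_g(\ell;\lambda)=\sum_\mu\prod_v v_0(\ell;\mu|_{x_v}).
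\end{equation}
Here $\mu$ runs through the labelings of $\bigcup_vx_v$ by weights which
agree with $\lambda$ at the marked points, and which give dual weights to
the two branches of each node.

\begin{lemma}\label{UFD.thm}
The prime divisors of $\cM(C,x)$ correspond to the homogeneous prime
elements of $R=R(C,x)$, up to scalars. Every rational section of a line
bundle is a quotient of homogeneous elements of $R$. If $R$ is Noetherian,
then it is a UFD.
\end{lemma}

\begin{proof}
The stack is smooth and integral, and its global functions are constant. So
each effective divisor is the divisor of a homogeneous element, which is
unique up to a scalar. As the grading group is free, primality can be
tested on homogeneous elements. This gives the first two assertions. By
induction on the level, each nonconstant homogeneous element is a product
of primes. Inverting these elements gives a Laurent polynomial ring over a
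field, so Nagata's criterion applies.
\end{proof}

\begin{lemma}\label{special.thm}
Let $O$ be a complete discrete valuation ring with uniformizer $\varpi$.
Let $\mathcal X$ be a smooth $O$-stack with integral fibers
$\mathcal X_\eta$ and $\mathcal X_0$, and $\cL$ a line bundle with
$h^0(\mathcal X_0,\cL)<\infty$. Then $N=H^0(\mathcal X,\cL)$ is free of
rank $h^0(\mathcal X_\eta,\cL)$, and $N/\varpi N$ embeds in
$H^0(\mathcal X_0,\cL)$. In particular, for every $(C,x)$ over $k$,
\[
h^0(\cM(C,x),\cL(\ell;\lambda))\geq v_g(\ell;\lambda).
\]
\end{lemma}

\begin{proof}
The embedding is clear. A nonzero section on $\mathcal X_\eta$ has a finite
order along the prime divisor $\mathcal X_0$. Hence
$N[1/\varpi]=H^0(\mathcal X_\eta,\cL)$, and $N$ is $\varpi$-adically
separated. Since $O$ is complete, $N$ is finite, and so free. For the last
assertion, lift $(C,x)$ to the Witt ring of $k$.
\end{proof}

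\begin{lemma}\label{spread.thm}
Let $D$ be a domain of finite type over $\ZZ$, and $(C,x)$ a smooth pointed
curve over $D$, with $n\geq1$. Assume that the ring $R(C_\eta,x)$ of the
generic fiber is finitely generated. Then, after inverting a nonzero
element of $D$, there is a flat finitely generated graded $D$-algebra $R_D$
with $R_D\otimes_Dk\cong R(C_k,x)$ for every algebraically closed field $k$
over $D$.
\end{lemma}

\begin{proof}
We may assume that $D$ is regular. Let $\cT\to\cM(C,x)$ be the relative
spectrum of $\bigoplus\cL(\ell;\lambda)$, a torsor under a split torus.
Choose homogeneous generators of $R(C_\eta,x)=\Gamma(\cT_\eta,\cO)$. Their
poles lie over finitely many divisors of $\Spec D$, which we remove. Let
$R_D$ be the algebra they generate, and consider
$\pi:\cT\to Y=\Spec R_D$. By Lemma~\ref{UFD.thm}, $Y_\eta$ is geometrically
integral and geometrically normal.

The function field of $\cT_\eta$ is generated by its homogeneous elements,
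as one sees by writing a function in lowest terms as a quotient of Laurent
polynomials. By Lemma~\ref{UFD.thm}, it is the function field of $Y_\eta$.
A reduced stack is generically a gerbe. So a dense open substack of
$\cT_\eta$ is a gerbe over an open subset of $Y_\eta$.

Take a nonempty quasi-compact open substack of $\cM(C,x)$, and let $\cT'$
be its inverse image. The set $\pi(\cT'_\eta)$ is dense, constructible and
stable under the torus. So it misses only finitely many points of
codimension one, and these are homogeneous primes. Each of them is the
image of the generic point of the corresponding divisor of $\cT_\eta$.
Enlarging $\cT'$, we may assume that none is missed.

All these properties spread out. After shrinking $\Spec D$, the algebra
$R_D$ is flat, each $Y_k$ is a normal variety, and $\cT'_k\to Y_k$ is
generically a gerbe whose image contains all points of codimension one. A
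regular function on $\cT_k$ is then a rational function on $Y_k$ with no
poles.
\end{proof}

\section{The ring of the projective line}

\begin{theorem}\label{line.thm}
Let $G=\SL_r$. For every $p$ and every choice of marked points $x$, the
ring $R(\PP^1,x)$ is finitely generated and obeys the Verlinde formula.
\end{theorem}

\begin{proof}
The following construction works in characteristic zero as well. Represent
$x_j$ by $u_j\in k^2$. Choose a positive multiple $m$ of $r$ with
$m\geq n(r-1)$. Let $V_0$, $V_1$ and $W_1,\dots,W_n$ be vector spaces of
dimensions $m$, $m+r$ and $r-1$, respectively. For a linear map
$a:V_0\otimes k^2\to V_1$, write $a(u)=a(-\otimes u)$. Define the affine
scheme
\[
Z=\{(a,\xi_1,\dots,\xi_n)\mid \xi_j:V_1\to W_j,\ \xi_j\circ a(u_j)=0\}.
\]
Let $P$ be the set of those $a$ for which $a(u)$ is injective for all
$u\neq0$, and let $Z^\circ$ be the part of $Z$ over $P$. Then $Z^\circ$ is
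a vector bundle over $P$, and it has the dimension expected from the number
of equations.

\smallskip\noindent
{\em Step 1. We have $\dim(Z\setminus Z^\circ)\leq\dim Z^\circ-2$.}
Put $K_j=\Ker a(u_j)$ and $k_j=\dim K_j$. The dimension of the fiber of $Z$
over $a$ exceeds the generic one by $(r-1)\sum k_j$. Put
\[
\bar K=\sum_jK_j,\qquad K=\sum_jK_j\otimes u_j\subset\bar K\otimes k^2,
\]
and write $\dim\bar K=s$ and $\dim K=s+e$. Consider the map
$K\otimes\cO\to\bar K\otimes\cO(1)$ on $\PP^1$ whose fiber at $u$ is
induced by $k^2\to k^2/ku$. It is surjective away from $x$, and its kernel
on the fiber at $x_j$ is $K_j\otimes u_j$. Its image is globally generated,
so its cokernel has length at most $s$. Hence $e\geq0$ and
$\sum k_j\leq ne+s$.

For fixed $s$ and $e$, the pairs $(\bar K,K)$ depend on at most
$s(m-s)+(s+e)(s-e)$ parameters. The vanishing of $a$ on $K$ imposes
$(s+e)(m+r)$ conditions. So the maps $a$ with these invariants form a set
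of codimension at least $em+(s+e)r+e^2$. The part of $Z$ over this set has
dimension at most $\dim Z^\circ-c$, where
\[
c=em+(s+e)r+e^2-(r-1)(ne+s)\geq er+e^2+s.
\]
Thus $c\geq2$ unless $e=0$ and $s\leq1$. If $(e,s)=(0,1)$, then
$K=\bar K\otimes u_j$ for some $j$, which saves one parameter. If $s=0$,
then the fibers have the generic dimension, and the complement of $P$ has
codimension at least $r\geq2$. This proves the claim.

Therefore $Z$ is a normal complete intersection, and
$k[Z]=\Gamma(Z^\circ,\cO)$.

\smallskip\noindent
{\em Step 2. The ring $k[Z]$ is good for
$H=\GL(V_0)\times\GL(V_1)\times\prod\GL(W_j)$.}
Let $S$ be the coordinate ring of the ambient vector space of $Z$, and
$Q=\bigoplus_jV_0\otimes W_j^*$ the space of equations. Both $S$ and
$\Sym Q$ are good, by the Cauchy filtration and the tensor product theorem.
By (\ref{good.par}), $\GD(S\otimes\bigwedge^iQ)\leq i-1$ for $i\geq1$. By
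Step~1, the Koszul complex $S\otimes\bigwedge^\bullet Q$ resolves $k[Z]$.
Dimension shifting shows that $k[Z]$ is good. The resolution also shows
that the character of each graded piece of $k[Z]$ is independent of $x$ and
of the characteristic.

\smallskip\noindent
{\em Step 3. Conclusion.}
For $a\in P$, the cokernel $E$ of $V_0\otimes\cO(-1)\to V_1\otimes\cO$ is a
globally generated bundle of rank $r$ and degree $m$. Conversely, such a
bundle has a canonical resolution of this form, with $V_1=H^0(E)$ and
$V_0=H^0(E(-1))$. Trivializations of $\det V_0$ and $\det V_1$ amount to an
isomorphism $\det E\cong\cO(m)$ and a trivialization of the determinant of
cohomology. So $E\mapsto E(-m/r)$ identifies
$[P/\SL(V_0)\times\SL(V_1)]$ with the $\mathbb G_m$-torsor of $\Theta$ over
an open substack of $\Bun_{\SL_r}$. This substack contains the two points
of codimension at most one, namely $\cO^r$ and
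$\cO(1)\oplus\cO^{r-2}\oplus\cO(-1)$.

Let $U_j\subset\GL(W_j)$ be a maximal unipotent subgroup. The functions on
the fiber of $Z^\circ$ over $a$ form the algebra
$\bigotimes_j\Sym(E_{x_j}\otimes W_j^*)$, and
$\Sym(E_{x_j}\otimes W_j^*)^{U_j}$ is the Cox ring of the flag variety of
$E_{x_j}$. It follows that
\[
R(\PP^1,x)\cong k[Z]^{\SL(V_0)\times\SL(V_1)\times\prod U_j}.
\]
This ring is finitely generated \cite[Theorem~9]{Grosshans}. Its component
of degree $(\ell;\lambda)$ is the space of highest weight vectors in $k[Z]$
of an $H$-weight which depends only on $(\ell;\lambda)$. By Step~2, its
dimension is the same as in characteristic zero.
\end{proof}

\para
Let $A$ be a $k$-domain with finitely many actions $u_i$ ($i\in J$) of the
additive group. For $f\in A$, let $\deg_if$ be the degree of $u_i(y)f$ as a
polynomial in $y$. We define
\[
\Rees(A)=\bigoplus_{m\in\mathbb N^J}
\{f\in A\mid \deg_if\leq m_i\text{ for all }i\}\,t^m\subset A[t_i:i\in J].
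\]

\begin{lemma}\label{rees.thm}
Let $j\in J$, and let $\varphi:A\to A$ be $p^{-1}$-linear with
$\varphi(1)=1$. Assume that for all $f\in A$,
\[
p\deg_j\varphi(f)\leq\deg_jf,\qquad
p\deg_i\varphi(f)\leq\deg_if+p-1\quad(i\neq j).
\]
Then some $p^{-1}$-linear endomorphism of $\Rees(A)$ sends $t_j^{p-1}$ to
$1$.
\end{lemma}

\begin{proof}
Define $\Phi(f\,t_j^{p-1}t^{pm})=\varphi(f)t^m$, and let $\Phi$ kill the
terms with all other monomials in $t$. This map is $p^{-1}$-linear on
$A[t]$. If $f\,t_j^{p-1}t^{pm}\in\Rees(A)$, then
$p\deg_i\varphi(f)\leq pm_i+p-1$ for every $i$, including $j$. So
$\deg_i\varphi(f)\leq m_i$.
\end{proof}

\para\label{trace.par}
Let $\tau$ be the $p^{-1}$-linear map on $k[y_1,\dots,y_N]$ which sends
$(y_1\cdots y_N)^{p-1}y^{pa}$ to $y^a$ and kills the other monomials. It is
the Cartier operator written in the basis $dy_1\wedge\dots\wedge dy_N$, so
up to a scalar it does not depend on the coordinates. Clearly
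$p\deg_{y_1}\tau(f)\leq\deg_{y_1}f-(p-1)$. Hence for any polynomial
$\sigma$,
\begin{equation}\label{trace.eq}
p\deg_{y_1}\tau(\sigma^{p-1}f)\leq\deg_{y_1}f+(p-1)(\deg_{y_1}\sigma-1).
\end{equation}

We write $R_3=R(\PP^1,(0,\infty,1))$. In characteristic zero, the next
lemma is the well-known description of three-point conformal blocks.

\begin{lemma}\label{three.thm}
For any $G$ and in any characteristic, $R_3\cong\Rees(A_G)$, where $A_G$ is
equipped with the actions of the root subgroups $u_\alpha$,
$\alpha\in\hat\Pi$. The component of degree $(\ell;\lambda,\mu,\nu)$
corresponds to
\[
\{v\in\nabla(\nu)_{\mu^*-\lambda}\mid
\deg_\alpha v\leq m_\alpha\text{ for all }\alpha\in\hat\Pi\},
\]
where $m$ is obtained from $(\ell,\lambda)$ by {\rm(\ref{degree.eq})}.
\end{lemma}

\begin{proof}
Let $z$ be the coordinate on $\PP^1$. The stack
$\cM_2=\cM(\PP^1,(0,\infty))$ is the quotient of the affine flag variety at
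$0$ by the opposite Iwahori subgroup $I^-\subset G[z^{-1}]$. Its points are
indexed by the affine Weyl group, and the codimension of a point is the
length \cite{Faltings03}. The open point has stabilizer $T$. The points
$s_\alpha$ of codimension one are indexed by $\hat\Pi$.

The component in question is the space of sections on $\cM_2$ of
$\cL(\ell;\lambda,\mu)\otimes\mathcal V$, where $\mathcal V$ is the bundle
associated with the action of $I^-$ on $\nabla(\nu)$ through evaluation at
$z=1$. A section over the open point is a vector
$v\in\nabla(\nu)_{\mu^*-\lambda}$. It extends to $\cM_2$ if and only if it
has no pole at any $s_\alpha$.

The Schubert line of type $\alpha$ through the base point consists of
$s_\alpha$ and of one orbit of an affine root subgroup of $I^-$. This
subgroup is $u_\alpha(y)$ for $\alpha\in\Pi$, and $u_{-\theta}(yz^{-1})$
for $\alpha=-\theta$. A pole at $s_\alpha$ can be detected on this line,
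since its leading coefficient does not vanish at the point $s_\alpha$. On
the line, our section is $y\mapsto\epsilon\otimes u_\alpha(y)v$, where
$\epsilon$ is the translation invariant rational section of
$\cO(m_\alpha)$. The order of $\epsilon$ at $s_\alpha$ is $m_\alpha$. So
the condition is $\deg_\alpha v\leq m_\alpha$.

Finally, $(\ell,\lambda)\mapsto m$ is a bijection onto $\ZZ^{\hat\Pi}$, and
evaluation at the base point is multiplicative.
\end{proof}

\begin{theorem}\label{zigzag.thm}
If $G=\SL_r$, then $R_3$ is strongly $F$-regular for every $p$.
\end{theorem}

\begin{proof}
The ring is finitely generated by Theorem~\ref{line.thm}. The element
$t=t_{-\theta}$ is the section of $\Theta$ which vanishes on the nontrivial
bundles. Its nonvanishing locus is $[(G/B)^3/G]$, so
\[
R_3[1/t]\cong(A_G^{\otimes3})^G[t^{\pm1}]\cong(A_G\otimes A_G)^U[t^{\pm1}].
\]
The algebra $A_G\otimes A_G$ is Gorenstein, $F$-rational and $G$-$F$-pure
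\cite[Lemmas~3.8, 4.7 and 4.11]{Has}. The $U$-invariants of such a
positively graded algebra are strongly $F$-regular
\cite[Corollary~4.13]{Has}. Thus $R_3[1/t]$ is strongly $F$-regular. By
Lemma~\ref{F.thm}~{\bf(i)}, it suffices to find $\varphi:A_G\to A_G$ as in
Lemma~\ref{rees.thm}, with $j=-\theta$.

Choose $w$ in the Weyl group so that, modulo $(1,\dots,1)$,
\[
w\rho=(1,3,5,\dots,6,4,2).
\]
That is, we list the odd numbers up to $r$ in increasing order, and then
the even ones in decreasing order. We have
\begin{equation}\label{zigzag.eq}
|\langle w\rho,\theta^\vee\rangle|=1,\qquad
|\langle w\rho,\alpha^\vee\rangle|\leq2\quad(\alpha\in\Pi).
\end{equation}
Let $f_\pm\in\nabla(\rho)$ be extremal vectors of weights $\pm w\rho$, and
put
\[
\sigma=f_+f_-\in\nabla(2\rho)=H^0(G/B,\omega^{-1}).
\]
For an extremal vector of weight $\eta$, the degree $\deg_\alpha$ is
$\max(0,-\langle\eta,\alpha^\vee\rangle)$. Hence
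$\deg_\alpha\sigma=|\langle w\rho,\alpha^\vee\rangle|$ for every root
$\alpha$.

The Cartier operator of $G/B$ gives maps
$\tau:\nabla(p\nu+2(p-1)\rho)\to\nabla(\nu)$. The section $\sigma^{p-1}$ is
a translate of the product of a highest and a lowest weight vector of the
Steinberg module. This product splits $G/B$ \cite[Theorem~2.3.1]{BK}, so
after scaling we have $\tau(\sigma^{p-1})=1$. Put
$\varphi(f)=\tau(\sigma^{p-1}f)$ for $f\in\nabla(p\nu)$, and let $\varphi$
kill the other components of $A_G$.

Let $\alpha\in\hat\Pi$. Choose a maximal unipotent subgroup $N$ which is
normalized by $T$ and contains $u_\alpha$. Its open orbit in $G/B$ is an
affine space, with coordinates in which $u_\alpha$ translates $y_1$ and
fixes the others. Trivialize the line bundles on this orbit by
$N$-invariant sections. Then $\deg_\alpha$ becomes $\deg_{y_1}$, and $\tau$
becomes the map of (\ref{trace.par}), up to a scalar. The required
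inequalities follow from (\ref{trace.eq}) and (\ref{zigzag.eq}).
\end{proof}

For $\SL_2$ we can allow any number of points. The relation to Nagata's
action used below is due to Mukai \cite{Mukai}, and the splitting by two
Hankel determinants appears in \cite{CMSV}.

\begin{proposition}\label{hankel.thm}
If $G=\SL_2$, then $R(\PP^1,x)$ is strongly $F$-regular for every $p$ and
every $x$.
\end{proposition}

\begin{proof}
Let $n\geq3$, and let $z_j\in k$ be the coordinate of $x_j$. The ring
$R=R(\PP^1,x)$ is finitely generated by Theorem~\ref{line.thm}. An
elementary modification at $x_1$ identifies $\cM(\PP^1,x)$ with the stack
of parabolic bundles with determinant $\cO(1)$. Outside codimension two,
the underlying bundle is $\cO\oplus\cO(1)$. Its group of automorphisms of
determinant one is $\mathbb G_m\ltimes\mathbb G_a^2$. Hence
\[
R\cong k[t_1,y_1,\dots,t_n,y_n]^{\mathbb G_a^2},\qquad
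y_j\mapsto y_j+(a+bz_j)t_j.
\]
Put $c_j=\prod_{i\neq j}(z_j-z_i)^{-1}$ and
$s_d=\sum_jc_jz_j^dy_j/t_j$ for $0\leq d\leq N=n-3$. Since
$\sum_jc_jz_j^d=0$ for $d\leq n-2$, we have
$R[1/t_1\cdots t_n]=A[t_1^{\pm1},\dots,t_n^{\pm1}]$ with
$A=k[s_0,\dots,s_N]$. It follows that $R=\Rees(A)$, where the $j$th action
is translation along $(1,z_j,\dots,z_j^N)$.

Fix $j$. Translating the coordinate on $\PP^1$, we may assume that $z_j=0$.
Let
\[
\sigma=\det(s_{a+b})_{0\leq a,b\leq N/2}\cdot
\det(s_{a+b+1})_{0\leq a,b\leq(N-1)/2}.
\]
This form has degree $N+1$, and its lexicographic leading term is
$s_0\cdots s_N$. So $\tau(\sigma^{p-1})=1$. Each of our translations
changes the two matrices by matrices of rank at most one, and the $j$th
does not change the second matrix. Thus $\deg_i\sigma\leq2$ for all $i$,
and $\deg_j\sigma\leq1$. By (\ref{trace.eq}) and Lemma~\ref{rees.thm}, some
$p^{-1}$-linear endomorphism of $R$ sends $t_j^{p-1}$ to $1$.

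This holds for every $j$, and $R[1/t_1\cdots t_n]$ is regular. By
Lemma~\ref{F.thm}~{\bf(i)} and descending induction, $R[1/t_1\cdots t_j]$
is strongly $F$-regular for $j=n,\dots,0$.
\end{proof}

\para
Let $\Sigma(G)$ be the set of primes $p$ such that, over
$\bar{\mathbb F}_p$, the ring $R_3$ is not finitely generated, or is not
strongly $F$-regular, or does not obey the Verlinde formula. Any other
algebraically closed field of characteristic $p$ gives the same condition.
By Theorems~\ref{line.thm} and \ref{zigzag.thm}, $\Sigma(\SL_r)$ is empty.
The use of Fano moduli spaces in the next proof follows the treatment of
$\SL_r$ in \cite{MY} and \cite{SZ1}.

\begin{proposition}\label{finite.thm}
For every $G$, the set $\Sigma(G)$ is finite.
\end{proposition}

\begin{proof}
We first work over $\mathbb C$, with $\cM=\cM(\PP^1,x)$ and $n\gg0$. The
anticanonical bundle of $\cM$ is $\cL(2h^\vee;2\rho,\dots,2\rho)$. It
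corresponds to the parabolic weight $\eta=\rho/h^\vee$, which lies in the
open fundamental alcove. The semistable locus for this weight has a normal
projective good quotient $M$, which is geometric on the stable locus. A
power of the anticanonical bundle descends to an ample line bundle on $M$.
For these facts, see \cite{BR}, \cite{TW} and \cite[Section~9]{Teleman}.

We claim that outside codimension two, the points of $\cM$ are stable and
have automorphism group $Z(G)$. It suffices to fix one of the two bundles
$E$ which have codimension at most one in $\Bun_G$, and to vary the flags.
The summands of $\ad E$ have degrees between $-2$ and $2$. So an
automorphism of $E$ outside $Z(G)$ acts trivially on at most four fibers of
the flag bundle. Hence the tuples of flags fixed by some such automorphism
form a set of codimension at least $n-4-\dim\operatorname{Aut}E$.

Now consider a reduction $E_P$ of $E$ to a maximal parabolic subgroup $P$.
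Put $N=\ad E/\ad E_P$ and $d=\deg N$. The summands of $N$ have degree at
least $-2$, so the reductions of degree $d$ depend on at most $d+2\dim G/P$
parameters. The parabolic degree of $N$ is
\[
d+\sum_j\sum_{\alpha\in\Phi_j}\alpha(\eta),
\]
where $\Phi_j$ is a set of $\dim G/P$ roots determined by the position of
the $j$th flag relative to $E_P$. The flags in this position form a set of
codimension $c_j=\#\{\alpha\in\Phi_j\mid\alpha(\eta)<0\}$. Let
$\varepsilon>0$ be the least fractional part of $\alpha(\eta)$ over all
roots $\alpha$. Then
$c_j+\sum_{\Phi_j}\alpha(\eta)\geq\varepsilon$. If $E_P$ violates
stability, then the parabolic degree is nonpositive, and so
$\sum c_j-d\geq n\varepsilon$. Thus the nonstable tuples form a set of
codimension at least $n\varepsilon-2\dim G/B$. This proves the claim.

Every prime divisor of $M$ is dominated by a divisor of the semistable
locus. So, after removing closed subsets of codimension at least two on
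both sides, $\cM$ is a $Z(G)$-gerbe over $M$. A line bundle on which $Z(G)$
acts nontrivially has no sections. Therefore $R(\PP^1,x)$ is the Cox ring
of $M$, and $-K_M$ is $\mathbb Q$-Cartier and ample. Locally, $M$ is a
reductive quotient of a smooth variety, so it is log terminal
\cite{Schoutens}. The Cox ring of a log terminal Fano variety is finitely
generated \cite[Corollary~1.3.2]{BCHM} and log terminal \cite{GOST}. Thus
its direct summand $R_3$ is finitely generated, and has rational
singularities \cite{Boutot}. Being a UFD, $R_3$ is Gorenstein
\cite{Murthy}.

Apply Lemma~\ref{spread.thm} to the three-pointed line over $\ZZ$. For
almost all $p$, the ring $R_3$ in characteristic $p$ is a fiber of a flat
model of the complex ring. So it is finitely generated and obeys the
Verlinde formula. It is strongly $F$-regular for almost all $p$ by
\cite[(1.1), (5.2)]{Hara}.
\end{proof}

\section{The main result}

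\para\label{degenerate.par}
Let $O=k[[\varpi]]$, with fraction field $K$. Let $(\mathcal C,x)$ be a
stable pointed curve over $O$, with $n\geq1$ and with smooth generic fiber
$C$ of genus $g$. Assume that the normalization of the special fiber $C_0$
is a disjoint union of projective lines $C_v$. With $x_v$ as in
(\ref{verlinde.par}), put $R_v=R(C_v,x_v)$.

\begin{proposition}\label{glue.thm}
If every $R_v$ is finitely generated and obeys the Verlinde formula, then
the same holds for $R(C_{\bar K},x)$. If moreover every $R_v$ is strongly
$F$-regular, then $R(C_{\bar K},x)$ is a strongly $F$-regular Gorenstein
UFD.
\end{proposition}

\begin{proof}
The stack $\Bun_G(\mathcal C)$ is regular, and its special fiber is a
principal prime divisor. So $\Theta$ extends from the generic fiber,
uniquely up to isomorphism. We check that its restriction to $\Bun_G(C_0)$
is the product of the pullbacks of the bundles $\Theta$ of the $C_v$. This
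is true for the $2h^\vee$-th powers, which are inverses of determinants of
cohomology of the adjoint bundle. So it suffices to see that
$\Pic\Bun_G(C_0)$ is torsion free. The bundles which are trivial on all the
$C_v$ form an open substack $[G^a/G^b]$, where $a$ is the number of nodes
and $b$ that of components. This substack has trivial Picard group and only
constant units. Hence $\Pic\Bun_G(C_0)$ is freely generated by the divisors
in its complement.

Let $R^O$ and $R^0$ be the sums of the spaces of sections of the
$\cL(\ell;\lambda)$ on $\cM(\mathcal C,x)$ and on $\cM(C_0,x)$,
respectively. Let $D\subset\bigotimes_vR_v$ be the sum of the components in
which all the levels agree, and the weights at the two branches of each
node are dual. These degrees form a subgroup. So $D$ is finitely generated,
and is a direct summand subring. By (\ref{factor.eq}) and our assumption,
$\dim D_{\ell,\lambda}=v_g(\ell;\lambda)$.

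A bundle on $C_0$ is a bundle on the normalization together with an
isomorphism between the two fibers over each node. Thus $\cM(C_0,x)$ is
affine over the stack of parabolic bundles on $(\coprod C_v,x)$. Its sheaf
of algebras is associated with the tensor product of one copy of the
$G\times G$-algebra $k[G]$ for each node. Filter this sheaf by the tensor
product of the filtrations in (\ref{good.par}), and give $R^0$ the induced
filtration $F_\bullet$. The latter is exhaustive, because the stack is
integral and the graded pieces of the sheaf are vector bundles. Sections
with coefficients in $\nabla(\mu)$ at a point are the same as sections of
the line bundle of weight $\mu$ on the flag bundle at that point. So
(\ref{gr.eq}) and the left exactness of $H^0$ give an embedding of graded
algebras $\gr R^0\hookrightarrow D$. Using Lemma~\ref{special.thm} twice,
we obtain
\[
v_g(\ell;\lambda)\leq\dim_KR(C,x)_{\ell,\lambda}
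\leq\dim_kR^0_{\ell,\lambda}\leq\dim_kD_{\ell,\lambda}=v_g(\ell;\lambda).
\]
All these are therefore equalities. This proves the Verlinde formula, and
also that
\[
\gr R^0=D,\qquad R^O/\varpi R^O=R^0.
\]
Lifts of homogeneous generators of $D$ generate $R^0$. Their lifts generate
$R^O$, by Nakayama's lemma in each degree. So $R(C,x)=R^O[1/\varpi]$ is
finitely generated.

Assume that the $R_v$ are strongly $F$-regular. Then so is $D$, by
Lemma~\ref{F.thm}~{\bf(ii)}. The Rees ring $\bigoplus_iF_iR^0\,u^i$ is
positively graded by $\ell+i$, and its quotient by $u$ is $D$. By
Lemma~\ref{F.thm}~{\bf(iv)}, $R^0[u^{\pm1}]$ is $F$-rational. Hence so is
$R^0$, by faithful flatness. By {\bf(iv)} again, $R^O$ and $R(C,x)$ are
$F$-rational. The same argument applies after any finite extension of $K$,
since the special fiber does not change. So $R(C_{\bar K},x)$ is
$F$-rational by {\bf(v)}. It is a UFD by Lemma~\ref{UFD.thm}, and we
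conclude by Lemma~\ref{F.thm}~{\bf(iii)}.
\end{proof}

\begin{theorem}\label{main.thm}
The set $\Sigma(G)$ is finite, and it is empty for $G=\SL_r$. Let
$p\notin\Sigma(G)$ and $2g-2+n>0$. Then for all geometric points $(C,x)$ of
a dense open subset of $M_{g,n}\otimes\mathbb F_p$, the ring $R(C,x)$ is a
finitely generated strongly $F$-regular Gorenstein UFD, and it obeys the
Verlinde formula.
\end{theorem}

\begin{proof}
The first sentence was proved in Section~3. The maps forgetting marked
points are open, so we may assume that $n\geq3$. Take a stable curve $C_0$
of type $(g,n)$ over $k=\bar{\mathbb F}_p$ such that each $C_v$ is a line
with three special points. Take \'etale coordinates on $\overline M_{g,n}$
centered at $C_0$, and send them to elements of $\varpi k[[\varpi]]$ which
are algebraically independent over $k$. We get a family as in
(\ref{degenerate.par}), whose generic fiber lies over the generic point of
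$M_{g,n}\otimes\mathbb F_p$. By Proposition~\ref{glue.thm}, the conclusion
holds for $C_{\bar K}$.

Apply Lemma~\ref{spread.thm} to an integral affine \'etale chart $\Spec D$
of $M_{g,n}\otimes\mathbb F_p$. This gives finite generation and the
Verlinde formula on a dense open subset. Shrinking further, choose
$c\in R_D$, nonzero in every fiber, such that $R_D[1/c]$ is smooth over
$D$. Consider the product of $c$ and the relative Frobenius map
\[
R_D\otimes_{D,F^e}D\longrightarrow R_D.
\]
It is a map of finite modules over its source. For some $e$ it splits on
the geometric generic fiber. So it splits on the generic fiber, and hence
over a dense open subset of $\Spec D$. The geometric fibers over this
subset are strongly $F$-regular by Lemma~\ref{F.thm}~{\bf(i)}. They are
Gorenstein UFDs by Lemmas~\ref{UFD.thm} and \ref{F.thm}~{\bf(iii)}.
\end{proof}

By a {\em Mumford curve} we mean a smooth projective curve over $\bar K$
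which has, over some finite extension of $K$, a semistable model whose
special fiber has only rational components.

\begin{corollary}\label{mumford.thm}
Let $G=\SL_r$, and let $p$ be any prime. Let $C$ be $\PP^1$ or a Mumford
curve, with arbitrary marked points $x$. Then $R(C,x)$ is a finitely
generated UFD, and it obeys the Verlinde formula. If $r=2$, then it is also
Gorenstein and strongly $F$-regular.
\end{corollary}

\begin{proof}
Passing to the stable model of $(C,x)$ adds only rational components. So
the assertions follow from Theorem~\ref{line.thm}, Lemma~\ref{UFD.thm}, and
Propositions~\ref{hankel.thm} and \ref{glue.thm}.
\end{proof}

\section{Applications}

The strong $F$-regularity of the single ring $R(C,x)$ takes care of all
stability conditions at once.

\begin{theorem}\label{global.thm}
Assume that $R=R(C,x)$ is finitely generated and strongly $F$-regular. Let
$\cU\subset\cM(C,x)$ be a nonempty open substack, and $\pi:\cU\to M$ a
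morphism to a projective variety such that $\pi_*\cO_{\cU}=\cO_M$. Then $M$
is globally $F$-regular.
\end{theorem}

\begin{proof}
We may assume that $\dim M>0$. Let $L$ be a very ample line bundle on $M$.
Pull back a hyperplane section through a point of $\pi(\cU)$, and take its
closure in $\cM(C,x)$. This gives an extension $\cL$ of $\pi^*L$ of
positive level. Put
\[
R_{\cU}=\bigoplus_{\ell,\lambda}H^0(\cU,\cL(\ell;\lambda)),\qquad
S=\bigoplus_{m\in\ZZ}H^0(M,L^m)=\bigoplus_{m\in\ZZ}H^0(\cU,\cL^m).
\]
Then $S$ is a direct summand subring of $R_{\cU}$. By Lemma~\ref{UFD.thm},
$R_{\cU}$ is the intersection of the homogeneous localizations of $R$ at
those homogeneous prime elements whose divisors meet $\cU$. So every
$p^{-e}$-linear endomorphism of $R$ extends to $R_{\cU}$.

Choose a nonzero homogeneous $c\in S$ such that $S[1/c]$ is regular, and
write $c=a/b$ with $a,b\in R$. There is a $p^{-e}$-linear map
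$\varphi:R\to R$ with $\varphi(a)=1$. The map $f\mapsto\varphi(bf)$,
followed by the projection to $S$, is a $p^{-e}$-linear endomorphism of $S$
which sends $c$ to $1$. By Lemma~\ref{F.thm}~{\bf(i)}, $S$ is strongly
$F$-regular.
\end{proof}

Thus for $p\notin\Sigma(G)$ and $(C,x)$ general, every projective GIT
quotient of an open substack of $\cM(C,x)$ is globally $F$-regular. For
vector bundles we use the moduli spaces of Mehta and Seshadri \cite{MS}.
The case $n=0$ is that of ordinary semistable bundles.

\begin{corollary}\label{vector.thm}
Let $p$ be any prime and $r\geq2$. Assume that $(C,x)$ is general, or that
$r=2$ and $C$ is $\PP^1$ or a Mumford curve, with $x$ arbitrary. Then every
nonempty moduli space $M$ of semistable parabolic bundles on $(C,x)$ of
rank $r$ with fixed determinant is globally $F$-regular. In particular, $M$
is Frobenius split, the section ring of every ample line bundle on $M$ is
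Cohen--Macaulay, and $H^i(M,N)=0$ for $i>0$ and every nef line bundle $N$.
The open set implicit in the word ``general'' does not depend on the
determinant, the flag types or the weights.
\end{corollary}

\begin{proof}
Adding points with trivial parabolic structure, we may assume that
$n\geq3$. Let $\Lambda$ be the determinant, and $\cM_\Lambda$ the stack of
bundles $E$ with an isomorphism $\det E\cong\Lambda$ and with full flags at
$x$. The variety $M$ is a GIT quotient, and the maps which forget parts of
the flags have flag varieties as fibers. So there is a morphism $\pi$ from
an open substack of $\cM_\Lambda$ to $M$ with $\pi_*\cO=\cO$.

The elementary modification along the hyperplane of the flag at $x_1$ is an
isomorphism $\cM_\Lambda\cong\cM_{\Lambda(-x_1)}$. Repeating it until $r$
divides the degree, and twisting by a line bundle, we get
$\cM_\Lambda\cong\cM(C,x)$ for $G=\SL_r$. Now Theorem~\ref{global.thm}
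applies, by Theorem~\ref{main.thm} or Corollary~\ref{mumford.thm}. The
stated consequences hold for all globally $F$-regular varieties
\cite{Smith}.
\end{proof}

\section{The torsion primes}

Write $\theta^\vee=\sum_{\alpha\in\Pi}a_\alpha\alpha^\vee$. The {\em torsion
primes} of $G$ are the primes which divide some $a_\alpha$. There are none
in types $A$ and $C$. They are $2$ for $B_l$ ($l\geq3$), $D_l$ ($l\geq4$)
and $G_2$; $2$ and $3$ for $F_4$, $E_6$ and $E_7$; and $2$, $3$ and $5$ for
$E_8$.

\begin{theorem}\label{torsion.thm}
Let $\beta\in\Pi$, and let $\omega$ be the corresponding fundamental
weight. The component of $R_3$ of degree $(a_\beta;\omega,\omega^*,\theta)$
has dimension one if the characteristic divides $a_\beta$. It is zero
otherwise, and in particular in characteristic zero. So the Verlinde
formula fails for $R_3$ at every torsion prime, and all torsion primes
belong to $\Sigma(G)$.
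\end{theorem}

\begin{proof}
For $(\ell,\lambda)=(a_\beta,\omega)$ we have $m_\beta=1$, and $m_\alpha=0$
for the other $\alpha\in\hat\Pi$. By Lemma~\ref{three.thm}, we must find
the vectors $v\in\nabla(\theta)_0$ with $\deg_\alpha v\leq m_\alpha$ for
all $\alpha\in\hat\Pi$.

As $G$ is simply connected, $\nabla(\theta)$ is the dual of its Lie
algebra. So $\nabla(\theta)_0=\operatorname{Hom}(Q^\vee,k)$, where $Q^\vee$
is the coroot lattice. For $v$ in this space,
\[
u_\alpha(y)v=v\pm y\,v(\alpha^\vee)\,e_{-\alpha}^*,
\]
where $e_{-\alpha}^*$ belongs to the dual of a Chevalley basis. Our
conditions therefore say that $v(\alpha^\vee)=0$ for all
$\alpha\in\hat\Pi\setminus\{\beta\}$. The quotient of $Q^\vee$ by these
coroots is $\ZZ/a_\beta\ZZ$. Hence the component is
$\operatorname{Hom}(\ZZ/a_\beta\ZZ,k)$.
\end{proof}

\begin{remark}
The only type in which we have not decided whether $\Sigma(G)$ is empty is
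$C_l$, $l\geq2$. There the weight $w\rho=(1,3,5,\dots,6,4,2)$ again
satisfies (\ref{zigzag.eq}), so the splitting constructed in the proof of
Theorem~\ref{zigzag.thm} exists for every $p$. What is missing is an
analogue of Theorem~\ref{line.thm}.
\end{remark}

\end{document}
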